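# Bidding Is as Hard as Playing: Exact Equilibria of First-Price Auctions with Independent Binary Values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Independence is usually what makes an auction tractable. Exact equilibria of first-price auctions are known to be FIXP-hard when bidders hold different beliefs about one another, because a reduction can then choose who reacts to whom. With independent private values, all bidders face nearly the same competition.

We show that computing an exact Bayes–Nash equilibrium of a discrete first-price auction with independent private values and uniform tie-breaking is FIXP-complete, even when every value is 0 or 1. In fact, the Nash equilibria of any three-player game are, up to an affine change of each coordinate, exactly a projection of the equilibria of such an auction. To our knowledge, no FIXP-hardness result was known for first-price auctions with a common prior.

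## 1 Introduction

### 1.1 First-Price Auctions: Subjective Beliefs vs Independent Values

The equilibrium analysis of first-price auctions began with Vickrey in 1961 [1]. Each of $n$ bidders privately learns her value for an item and submits a sealed bid, here from a given finite list. The highest bidder wins and pays her bid. Ties are broken uniformly at random. In a Bayes–Nash equilibrium, every bidder bids optimally given her value and her beliefs about the others.

In the standard model of *independent private values*, the values are drawn independently from commonly known distributions. What is known about the complexity of equilibria depends heavily on whether this assumption is made.

- With *subjective* beliefs, two bidders may disagree about the distribution of a third. For continuous values, Filos-Ratsikas, Giannakopoulos, Hollender, Lazos and Poças [2] proved that finding an approximate equilibrium is PPAD-complete and finding an exact one is FIXP-complete. PPAD-completeness was extended to discrete values in [3], and recently to a correlated common prior in [4].

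- With independent private values, Chen and Peng [5] gave a PTAS for uniform tie-breaking and proved PPAD-completeness when the tie-breaking rule is part of the input. For identically distributed values there are efficient algorithms, although deciding whether a pure equilibrium exists is NP-hard for discrete values [6]. With values in $\{0,1\}$ and a continuum of bids, the auction corresponds to a pricing game that Ireland [7] and McAfee [8] solved explicitly.

FIXP-completeness has also recently been established for Hylland–Zeckhauser markets [9] and for equilibrium problems in second-price auctions [10].

### 1.2 Our Results

Both hardness results of [2] need subjective beliefs, and that paper singles out common priors as a major open problem. We settle the problem for exact equilibria in the discrete model of [3]. Finding one is FIXP-complete under independent private values and uniform tie-breaking. This holds even if bidder $i$ has value 1 with some probability $q_i$ and value 0 otherwise.

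Our reduction captures the entire equilibrium set of a three-player game. It follows that a natural decision problem about these auctions is $\exists\mathbb R$-complete, and that every equilibrium of an auction can have exponential algebraic degree. The pricing game of [7, 8] also becomes FIXP-complete once prices are restricted to a finite menu.

The priors in our instances have atoms, and the bids, written in binary, are exponentially close together. We make no claim about atomless priors or coarse approximations.

### 1.3 Sketch of the Proof

We use the method by which Chen and Teng [11], following [12], proved hardness for Fisher markets. They build a *regulating* market that confines every equilibrium to a known region, and then encode a game by perturbations too small to break the regulation.

Our *bid-regulating* auction confines each bidder to one or two bids of our choice. As in [5], positive values are rare, so winning probabilities are nearly linear. The linearized game is pairwise zero-sum, and the exchange argument for such games (cf. [13]) shows that every equilibrium is close to a reference profile.

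After regulation we return to exact formulas. Draw a bidder with two bids as an arc between them. If two arcs cross, each contributes a multiplicative factor to the indifference condition of the other. If they share an end, the tie contributes an affine factor. Some arcs, the *wires*, carry numbers. Others, the *probes*, never cross or touch one another, so their indifference conditions are exact equations among the wires. With these equations we evaluate quadratic polynomials $F_1,\dots,F_d$.

It remains to make input $s$ react to the sign of $F_s$. A dedicated probe records this sign, and the input imitates the probe, as in imitation games [14]. The difficulty is that influence in a nearly zero-sum game is reciprocal, while any reverse influence would corrupt $F_s$. We connect the two through a circuit computing $x\cdot(1/x)$. It transmits exactly nothing forwards. Since a tie affects its two participants slightly differently, it transmits a small nonzero signal backwards.

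## 2 Preliminaries

### 2.1 Complexity of Exact Nash Equilibria

The class FIXP [15] consists of the search problems that reduce to finding a fixed point of a continuous self-map of a convex polytope, given by an algebraic circuit over $\{+,-,\times,/,\max,\min\}$. Reductions run in polynomial time and are *separable linear*: each coordinate of the recovered solution is a rational affine function of one coordinate of the given solution. Finding an exact Nash equilibrium of a three-player game is FIXP-complete [15].

Let QUADRATIC BOX be the following problem. Given rational polynomials $F_1,\dots,F_d$ of degree at most two, find $\mathbf p\in[-1,1]^d$ such that, for every $s\in[d]$,

$$F_s(\mathbf p)>0\implies p_s=1\qquad\text{and}\qquad F_s(\mathbf p)<0\implies p_s=-1.\tag{1}$$

Other boxes can be brought to this form coordinate by coordinate. We may assume that all coefficients lie in $[-1,1]$.

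**Lemma 1.** *Given a three-player game, one can construct in polynomial time an instance of QUADRATIC BOX whose solutions project exactly onto its Nash equilibria, up to an affine change of each coordinate.*

*Proof.* Use a variable $\sigma_{i,j}\in[0,1]$ for action $j$ of player $i$, and a variable $\tau_i\in[-1,1]$ for each player. Let $g_{i,j}(\sigma)$ be the bilinear payoff of this action, with the game scaled so that $|g_{i,j}|<1$ on the whole box. Assign the polynomial $g_{i,j}-\tau_i$ to $\sigma_{i,j}$, and $\sum_j\sigma_{i,j}-1$ to $\tau_i$.

In a solution, $\sum_j\sigma_{i,j}>1$ would force $\tau_i=1$ and hence all $\sigma_{i,j}=0$. A sum below 1 would force all $\sigma_{i,j}=1$. So the sum is 1. If $\sigma_{i,j}>0$, then $g_{i,j}\ge\tau_i$. A strictly better action would then have probability 1, which is impossible. Conversely, a Nash equilibrium gives a solution with $\tau_i=\max_jg_{i,j}$. $\square$

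### 2.2 Auctions with Independent Binary Values

An auction is given by rational probabilities $q_1,\dots,q_n\in(0,1)$ and rational bids $0=b_0<b_1<\dots<b_K<1$. Bidder $i$ has value 1 with probability $q_i$ and value 0 otherwise, independently of the others. As usual [2, 3], nobody bids above her value, so a bidder with value 0 bids 0.

We call the index $k$ of a bid its *level*. Let $m_{i,k}$ be the probability that bidder $i$ has value 1 and bids $b_k$. Thus $\sum_km_{i,k}=q_i$, and her *bidding probabilities* are $m_{i,k}/q_i$. Put $G_{i,k}=1-\sum_{l>k}m_{i,l}$ for $k\ge0$, and $G_{i,-1}=0$. Ties can be broken by independent uniform priorities in $[0,1]$. Hence her utility for bidding $b_k$ with value 1 is

$$u_{i,k}=(1-b_k)H_{i,k},\qquad H_{i,k}=\int_0^1\prod_{j\ne i}\big((1-t)G_{j,k-1}+tG_{j,k}\big)\,dt.\tag{2}$$

**Definition 1.** *A profile $\mathbf m$ is an* equilibrium *if $m_{i,k}>0$ implies $u_{i,k}=\max_lu_{i,l}$.*

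Let AUCTION be the problem of finding an exact equilibrium. Expanding (2) in $t$ gives polynomial-size circuits for the utilities. Nash's map [16] on the bidding probabilities therefore places AUCTION in FIXP.

**Theorem 1 (Main).** AUCTION *is FIXP-complete.*

## 3 A Bid-Regulating Auction

Let $B\ge5$ be an integer constant, fixed in Section 5.4, and put $\phi_k=B^{-k}$. We use a small parameter $\lambda$ and set $\delta=\lambda^3$.

We write $O^*(t)$ for a quantity of absolute value at most $2^{K^c}t$, where $c$ is an absolute constant independent of $\lambda$. We take $\lambda=2^{-K^{c'}}$ for a sufficiently large constant $c'$. Each $O^*(\lambda)$ term below is then negligible against any positive quantity whose reciprocal is $O^*(1)$, such as $\phi_K$.

**Construction.** A *layout* has $O(K)$ bidders. Each has one or two *ends* in $[K]$, and weights $a_{i,k}$ that vanish away from her ends. There are three kinds of bidders.

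1. A *chord* has ends $k<l$ and weights $a_{i,k}=2\phi_k-4\phi_l$ and $a_{i,l}=2\phi_l$.
2. A *valve* has ends $k-1,k$ and weights $a_{i,k-1}=0$ and $a_{i,k}=2(\phi_{k-1}-\phi_k)$.
3. An *anchor* has one end $k$ and any rational weight $a_{i,k}\in[2\phi_k,5\phi_k]$.

Every positive weight is at least $\phi_K$. Chords and valves are called *arcs*, and the ends of an arc $e$ are $e^-<e^+$. We require that every level in $[K]$ has an anchor. We also require that the arcs, viewed as edges on the levels, form vertex-disjoint paths with at most three edges each.

Set $q_i=\delta\sum_ka_{i,k}$. The *reference profile* is $\mathbf m^*=\delta\mathbf a$. Starred quantities are evaluated at $\mathbf m^*$.

**Property 1 (Bid Regulation).** *Given a layout and a rational number $C_e=1+O^*(\lambda^4)$ for each arc, one can compute increasing bids $b_k=1/3+O^*(\delta)$, $k\in[K]$, in polynomial time such that:*

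1. *$u^*_{e,e^+}/u^*_{e,e^-}=C_e$ for every arc $e$;*
2. *at every profile $\mathbf m=\mathbf m^*+O^*(\lambda^4)$, each bidder prefers each of her ends to every level that is not one of her ends, by at least $\delta\phi_K/2$.*

*Moreover, level 0 is never a best response with value 1.*

*Proof.* For a vector $g$, write $\bar g(k)=g_k/2+\sum_{l>k}g_l$. At every profile, (2) gives

$$H_{i,k}=1-\sum_{j\ne i}\bar m_j(k)+O^*(\delta^2),\qquad k\in[K].\tag{3}$$

Let $c_k=\sum_i\bar a_i(k)-\phi_k$, and provisionally set $1-b_k=\frac23(1+\delta c_k)$. Then

$$u^*_{i,k}=\tfrac23\big(1+\delta\pi_i(k)\big)+O^*(\delta^2),\qquad\text{where }\pi_i(k)=\bar a_i(k)-\phi_k.$$

We claim that $\pi_i$ is constant on the ends of $i$ and smaller by at least $\phi_K$ elsewhere. At a level $j$ above all her ends, $\pi_i(j)=-\phi_j$. The remaining cases are as follows.

- A chord has $\pi_i=0$ at both ends. At any other level $j$ below her upper end, $\pi_i(j)\le2\phi_{j+1}-\phi_j\le-\phi_K$.
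- A valve has $\pi_i=\phi_{k-1}-2\phi_k>0$ at both ends. At $j<k-1$ it is smaller by $\phi_j-\phi_{k-1}$.
- An anchor of weight $a$ has $\pi_i(k)=a/2-\phi_k\ge0$. At lower levels it is smaller by at least $4\phi_k-a/2\ge\phi_k$.

The equations in item 1 therefore hold up to $O^*(\lambda^4)$. In each path of arcs, keep one provisional bid and solve these linear equations for the others. This moves each bid by $O^*(\lambda^4)$. The bids increase, because the anchors ensure

$$c_k-c_{k+1}=\tfrac12\sum_i(a_{i,k}+a_{i,k+1})-\phi_k+\phi_{k+1}\ge2\phi_{k+1}.$$

Level 0 gives utility at most $1/n\le1/2$, while every other level gives $2/3+O^*(\delta)$. Item 2 now follows from the claim and (3). $\square$

Call a profile *regular* if every bidder with value 1 bids only at her ends. A regular profile is described by one number per arc,

$$x_e=\frac{G_{e,e^-}}{G^*_{e,e^-}}=\frac{1-m_{e,e^+}}{1-\delta a_{e,e^+}}.\tag{4}$$

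A valve has $x_e\ge1$, and we call her *open* if $x_e>1$. Any numbers $x_e=1+O^*(\lambda^4)$, with $x_e\ge1$ for valves, define a regular profile.

Suppose arcs $e$ and $f$ share an end $k$. Let $\Psi_k(t)=\prod_j(1-(1-t)\delta a_{j,k})$, with the product over the anchors at $k$. Define

$$r_{ef}=\frac{G^*_{f,k}}{G^*_{f,k-1}}\cdot\frac{\int_0^1t\,\Psi_k(t)\,dt}{\int_0^1(1-t)\Psi_k(t)\,dt},\qquad\theta_{ef}=\frac{r_{ef}}{1+r_{ef}}.\tag{5}$$

If these anchors have total weight $T_k$, then

$$r_{ef}=1+\delta\,(a_{f,k}+T_k/3)+O^*(\delta^2).\tag{6}$$

Finally, let $L_c(x)=1+c(x-1)$ and $R_e=u_{e,e^+}/u_{e,e^-}$.

**Property 2 (Exact Ratios).** *At a regular profile, every arc $e$ satisfies*

$$R_e=C_e\prod_{\text{arcs }f\ne e}\frac{\chi_{ef}(e^+)}{\chi_{ef}(e^-)},\qquad
\chi_{ef}(k)=\begin{cases}x_f&\text{if }f^-<k<f^+,\\ L_{\theta_{ef}}(x_f)&\text{if }k=f^-,\\ L_{1-\theta_{ef}}(x_f)&\text{if }k=f^+,\\ 1&\text{otherwise.}\end{cases}\tag{7}$$

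*Proof.* We have $G_{f,k}=x_fG^*_{f,k}$ for $f^-\le k<f^+$, and every other $G_{j,k}$ has its reference value. Let $k$ be an end of $e$. A bidder with no end at $k$ contributes to (2) a factor independent of $t$. At most one arc $f\ne e$ ends at $k$. Together with the anchors she contributes

$$G_{f,k-1}\int_0^1(1-t)\Psi_k(t)\,dt+G_{f,k}\int_0^1t\,\Psi_k(t)\,dt.$$

At $\mathbf m^*$, the second term is a fraction $\theta_{ef}$ of this sum. Thus $H_{e,k}/H^*_{e,k}=\prod_f\chi_{ef}(k)$. $\square$

In particular, two arcs that are nested or disjoint, with no common end, do not affect each other's ratios.

## 4 Reduction from QUADRATIC BOX to AUCTION

Every chord will be a *wire* or a *probe*. The lower end of a wire is her *tail* and the upper end is her *head*. We say that wire $f$ *carries* $x_f$. Unless stated otherwise, $C_e=1$.

### 4.1 Gates and Modules

Gates occupy disjoint intervals of levels, in the order of evaluation. A wire has her tail in the gate that produces her and her head in the gate that reads her. An unused output has her head on a new level just after her gate. The equations of a gate are $R_e=1$ for its probes. By (7), wires passing over the gate do not appear in them.

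**Product gates.** There is one probe $e$. Strictly between her ends, on separate levels, lie the heads of at most two inputs and the tail of the output. The output is the product of the inputs divided by $C_e$. With no inputs this is a *constant gate*, the only gate in which we use $C_e\ne1$.

**Scaling gates.** There are three levels: the ends of a probe $e$ and one middle level. The input carries $x$ and the output carries $x'$. One of these two wires, $f$, shares an end with $e$. The *parameter* of the gate is $r=r_{ef}$, which we will set through the anchors. Write $\theta=r/(1+r)$ and $M_c(x)=1/L_c(1/x)$. Using $x/L_c(x)=M_{1-c}(x)$, formula (7) gives four types.

| Type | Head of input | Tail of output | Equation | Output $x'$ |
|---|---|---|---|---|
| 1 | $e^-$ | middle | $x'=L_{1-\theta}(x)$ | $L_{1/(1+r)}(x)$ |
| 2 | $e^+$ | middle | $x'L_{1-\theta}(x)=x$ | $M_{1/(1+1/r)}(x)$ |
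| 3 | middle | $e^+$ | $L_\theta(x')=x$ | $L_{1+1/r}(x)$ |
| 4 | middle | $e^-$ | $x'/L_\theta(x')=x$ | $M_{1+r}(x)$ |

**Forks.** Take a gate of type 3 or 4, and put the tail of a second output $x''$ on the next level. Enclose these four levels strictly within a second probe, whose equation is $x'x''=x$.

For type 3 this gives $(1-\theta)/x+\theta/x''=1$, that is, $x''=M_{-1/r}(x)$. For type 4 it gives $\theta x+(1-\theta)x''=1$, that is, $x''=L_{-r}(x)$.

The parameter of a gate always exceeds 1. The next lemma cancels it exactly.

**Lemma 2.** *There are networks of gates of fixed shape, called* modules, *with the following property. For every $r>1$, using only the parameters $r$, $(1+r)/2$ and $2r/(1+r)$, they compute the following functions exactly on inputs near 1:*

$$\mathrm{COPY}(x)=(x,x),\qquad\mathrm{INV}(x)=1/x,$$
$$\mathrm{ADD}(x,y)=x+y-1,\qquad\mathrm{PROD}(x,y)=1+(x-1)(y-1).$$

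*The module* INV *is a chain of gates whose first gate has type 1.*

*Proof.* Note that $L_c\circ L_{c'}=L_{cc'}$ and $M_c\circ M_{c'}=M_{cc'}$. Consider the five coefficients

$$\frac1{1+\rho},\qquad1+\frac1\rho,\qquad-\rho,\qquad-\frac{1+\rho}2,\qquad-\frac{2\rho}{1+\rho}.$$

For $\rho=r$, a single gate provides $L_c$ for each coefficient $c$ on this list. For $\rho=1/r$, a single gate provides $M_c$. The first three coefficients multiply to $-1$. The first and fourth multiply to $-1/2$, and the second and fifth multiply to $-2$. So chains of gates compute $L_c$ and $M_c$ for all $c\in\{-1,\pm\frac12,\pm2\}$.

Now $\mathrm{INV}=L_2\circ M_{-1}\circ L_{1/2}$, and the chain for $L_{1/2}$ can begin with a gate of type 1.

For COPY, use a fork of type 4. Follow its output $M_{1+r}(x)$ by $M_{-2/(1+r)}$ and $M_{-1/2}$. Follow its output $L_{-r}(x)$ by $L_{1/(1+r)}$, $L_{1+1/r}$ and $L_{-1}$.

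Finally, with product gates,

$$\mathrm{ADD}(x,y)=L_2\big(x\cdot L_{1/2}(y/x)\big),\qquad\mathrm{PROD}(x,y)=\mathrm{ADD}\big(xy,\,L_{-1}(\mathrm{ADD}(x,y))\big).\qquad\square$$

We need one more module. NULL applies COPY, applies INV to one copy, and multiplies the two results in a final product gate. Its output is exactly 1.

### 4.2 Setting up the Auction $\mathcal A$

Fix an instance $F_1,\dots,F_d$ of QUADRATIC BOX and put $\mu=\lambda^{15}$. We lay out the following parts from the lowest level upwards.

**Input blocks, one for each $s\in[d]$.** Block $s$ starts with the tail of a *source* wire $f_s$, which is meant to carry $1+\lambda^5p_s$. She enters a one-input product gate, followed by COPY.

One copy enters PROD together with the constant $1+\lambda^{10}$, giving $1+\mu p_s$. The other enters NULL, possibly followed by INV, giving the *null wire* of $s$. Whether INV is appended is a fixed choice made in Lemma 6. Only these two resulting wires leave the block.

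**Evaluation.** Put $p_0=1$ and write each $F_s$ as a nonempty sum of monomials $c\,p_jp_l$. For each monomial, produce $1+\mu c$, $1+\mu p_j$ and $1+\mu p_l$ by constant gates and COPY, and combine them by two PROD modules. Summing with ADD gives the *result wire* of $s$, which is meant to carry $1+\mu^3F_s(\mathbf p)$.

**Output probes.** For each $s$, a probe $o_s$ strictly encloses the heads of the result wire and the null wire of $s$, on separate levels. These probes occupy disjoint intervals.

**Valves.** The sources and the output probes are called *terminal*, and all other chords *internal*. For each terminal chord $e$, insert a new level just below $e^-$ and another just above $e^+$. Add a *lower valve* $v$ with ends $e^--1,e^-$ and an *upper valve* $v'$ with ends $e^+,e^++1$.

The paths formed by the arcs are now subpaths of probe–wire–probe or valve–chord–valve, as a layout requires.

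**Anchors.** Consider each module used above, taken as a whole. If its first level is $k_0$, we use $r=1+10\delta\phi_{k_0}$ in Lemma 2. Let $k$ be a level of this module shared by a probe $e$ and a wire $f$. The required parameter has the form $\hat r=1+\delta\nu+O(\delta^2)$, with $\nu\in\{5\phi_{k_0},10\phi_{k_0}\}$.

Let $T=3(\nu-a_{f,k})\ge9\phi_k$. Place $J=\lfloor T/(3\phi_k)\rfloor$ anchors of weight $T/J\in[3\phi_k,4\phi_k]$ at level $k$. Since modules have bounded length, $J=O(1)$. By (6), the expression

$$G^*_{f,k}\int_0^1t\,\Psi_k(t)\,dt-\hat r\,G^*_{f,k-1}\int_0^1(1-t)\Psi_k(t)\,dt$$

is $O^*(\delta^2)$. It is affine in the weight of any one anchor, with slope $\delta/6+O^*(\delta^2)$. Changing that weight by a rational amount $O^*(\delta)$ makes it zero, so that $r_{ef}=\hat r$ exactly. The weight stays in $[2\phi_k,5\phi_k]$.

Every other level $k$ receives one anchor of weight $2\phi_k$.

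**Bids.** Let $\kappa_e=\lambda^5$ for a source and $\kappa_e=\lambda^4$ for an output probe. For the two valves of $e$, set

$$C_v=1/L_{\theta_{ve}}(1-\kappa_e),\qquad C_{v'}=L_{1-\theta_{v'e}}(1+\kappa_e).\tag{8}$$

Both numbers equal $1+(\frac12+O^*(\delta))\kappa_e$. Property 1 now supplies the bids, which completes $\mathcal A$.

The numbers of bids and bidders are linear in the total number of monomials. Each number in the construction comes from explicit products and polynomial integrals, followed by a bounded number of linear equations. Hence all numbers have polynomial length, and the construction takes polynomial time.

### 4.3 Sketch of the Reduction

Given a profile $\mathbf m$ of $\mathcal A$, define $x_{f_s}$ by the last expression in (4), and let

$$p_s(\mathbf m)=(x_{f_s}-1)/\lambda^5.$$

This is a rational affine function of a single coordinate of $\mathbf m$. Theorem 1 thus follows from Lemma 1 and the next theorem, which is proved in Section 5.

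**Theorem 2.** *The set $\{\mathbf p(\mathbf m):\mathbf m\text{ is an equilibrium of }\mathcal A\}$ equals the set of solutions of (1) in $[-1,1]^d$.*

**Corollary 1.**

1. *It is $\exists\mathbb R$-complete to decide whether an auction with independent binary values has an equilibrium whose bidding probabilities lie in given intervals.*
2. *There are such auctions with $n$ bidders in which every equilibrium has a bidding probability of algebraic degree $2^{\Omega(n)}$.*
3. *Suppose zero-cost sellers choose prices from a common finite menu. A buyer sees seller $i$ independently with probability $q_i$, and buys from the cheapest seller seen, breaking ties uniformly. Finding an exact Nash equilibrium of this game is FIXP-complete.*

*Proof.* For item 1, membership follows from (2). Deciding whether a three-player game has an equilibrium with probabilities in given intervals is $\exists\mathbb R$-hard [17]. Lemma 1 and Theorem 2 transfer this to auctions.

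For item 2, use the box $[0,1]^d$ with $F_1=\frac12-p_1^2$ and $F_{s+1}=p_s-p_{s+1}^2$. The unique solution has $p_d=2^{-1/2^d}$, which has degree $2^d$. The auction has $O(d)$ bidders.

For item 3, take the prices $1-b_1,\dots,1-b_K$. Seller $i$ earns $q_iu_{i,k}$ at price $1-b_k$. Since level 0 is never a best response in $\mathcal A$, the two games have the same equilibria. Membership again follows from Nash's map. $\square$

## 5 Correctness of the Reduction

We start with two matrices. Let $\mathbf w$ assign a number in $[\frac14,\frac34]$ to each level shared by a probe and a wire. Write $\mathbf w^0$ for the assignment with all entries $\frac12$.

The matrix $\Lambda(\mathbf w)$ has a row for each probe $e$ and a column for each wire $f$. Its entry is:

- $+1$ if the tail of $f$ is strictly inside $e$, and $-1$ if the head is;
- $+w_k$ if the tail of $f$ is an end $k$ of $e$, and $-w_k$ if the head is;
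- $0$ otherwise.

Pair each internal probe with the wire she produces. In a fork, the inner probe produces $x'$ and then the outer probe produces $x''$. In this order, the submatrix of $\Lambda(\mathbf w)$ on internal probes and internal wires is triangular, with diagonal entries $1$ or $w_k$. Hence

$$\text{the internal submatrix of }\Lambda(\mathbf w)\text{ has an inverse with entries }O^*(1).\tag{9}$$

For wires $f$ and $g$, let $X_{fg}=\mathbf 1[g^-<f^+<g^+]-\mathbf 1[g^-<f^-<g^+]$. Distinct wires share no end. So $X$ is skew-symmetric, and $X_{fg}=0$ unless $f$ and $g$ cross.

### 5.1 The Bid-Regulation Property

Property 1 applies near the reference profile. We first show that all equilibria lie there.

**Lemma 3 (Bid Regulation).** *Every equilibrium of $\mathcal A$ is regular and satisfies $\mathbf m=\mathbf m^*+O^*(\lambda^4)$. Every chord has $R_e=1$. Every valve has $R_v\ge1$, with equality if she is open.*

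*Proof.* Level 0 is unused with value 1. Let $\Delta=\mathbf m-\mathbf m^*$. Then $\Delta=O^*(\delta)$ and $\sum_k\Delta_{i,k}=0$ for each $i$. By (3),

$$u_{i,k}-u^*_{i,k}=-\tfrac23\sum_{j\ne i}\bar\Delta_j(k)+O^*(\delta^2).\tag{10}$$

For any two bidders,

$$\sum_k\Delta_{i,k}\bar\Delta_j(k)+\sum_k\Delta_{j,k}\bar\Delta_i(k)=\Big(\sum_k\Delta_{i,k}\Big)\Big(\sum_k\Delta_{j,k}\Big)=0.$$

Therefore $\sum_{i,k}\Delta_{i,k}(u_{i,k}-u^*_{i,k})=O^*(\lambda^9)$. Let $U_i=\max_ku_{i,k}$ and $U_i^*=\max_ku^*_{i,k}$. Since $\mathbf m$ is an equilibrium, this estimate reads

$$\sum_{i,k}m^*_{i,k}(U_i-u_{i,k})+\sum_{i,k}m_{i,k}(U^*_i-u^*_{i,k})=\sum_{i,k}m^*_{i,k}(U^*_i-u^*_{i,k})+O^*(\lambda^9).$$

Only the probes of constant gates contribute to the sum on the right, and they have $C_e=1+O(\lambda^{10})$. All terms on the left are nonnegative, so both sums there are $O^*(\lambda^9)$.

By Property 1 and (8), $U_i^*-u^*_{i,k}\ge\lambda^5/4$ whenever $a_{i,k}=0$. We conclude that

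$$a_{i,k}>0\implies U_i-u_{i,k}=O^*(\lambda^6),\qquad a_{i,k}=0\implies m_{i,k}=O^*(\lambda^4).\tag{11}$$

In particular, $\Delta_i=O^*(\lambda^4)$ for anchors and valves.

For a chord $f$, let $\omega_f=\Delta_{f,f^-}$. Let $\iota_f(k)$ be $1$ strictly inside $f$, $\frac12$ at her ends, and $0$ elsewhere. Then $\bar\Delta_f(k)=-\iota_f(k)\omega_f+O^*(\lambda^4)$. For every arc $e$, (10) now gives

$$\tfrac32\,(u_{e,e^+}-u_{e,e^-})=\sum_{\text{chords }f\ne e}\big(\iota_f(e^+)-\iota_f(e^-)\big)\omega_f+O^*(\lambda^4).\tag{12}$$

By (11), the left side is $O^*(\lambda^6)$ for a chord, and is at least $-O^*(\lambda^6)$ for a valve. We apply this three times.

1. For the two valves of a terminal chord $f$, the sum in (12) equals $\omega_f/2$ and $-\omega_f/2$. So $\omega_f=O^*(\lambda^4)$ for all terminal chords.
2. For an internal probe $e$, the sum is $\sum_f\Lambda_{ef}(\mathbf w^0)\omega_f$. By (9), $\omega_f=O^*(\lambda^4)$ for all wires.
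3. For an internal wire $f$, the sum is $\sum_gX_{fg}\omega_g-\sum_e\Lambda_{ef}(\mathbf w^0)\omega_e$. By (9), transposed, $\omega_e=O^*(\lambda^4)$ for all probes.

Thus $\Delta=O^*(\lambda^4)$, and Property 1 shows that $\mathbf m$ is regular. Also $m_{i,k}>0$ whenever $a_{i,k}>0$. The statements about ratios now follow from Definition 1. $\square$

### 5.2 Two Lemmas on Terminal Chords

For a chord $e$, let $\hat R_e$ be the expression (7) with the factors of valves omitted. For internal chords, $\hat R_e=R_e$.

**Lemma 4.** *In an equilibrium, every terminal chord $e$ satisfies $|x_e-1|\le\kappa_e$, and*

$$\hat R_e<1\implies x_e=1+\kappa_e,\qquad\hat R_e>1\implies x_e=1-\kappa_e.$$

*Proof.* Let $v$ and $v'$ be her lower and upper valves. Their ends are consecutive levels, so they interact with no arc other than $e$. At every regular profile, (7) and (8) give

$$R_v=\frac{L_{\theta_{ve}}(x_e)}{L_{\theta_{ve}}(1-\kappa_e)},\qquad R_{v'}=\frac{L_{1-\theta_{v'e}}(1+\kappa_e)}{L_{1-\theta_{v'e}}(x_e)},\qquad R_e=\hat R_e\cdot\frac{L_{\theta_{ev'}}(x_{v'})}{L_{1-\theta_{ev}}(x_v)}.\tag{13}$$

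The inequalities $R_v,R_{v'}\ge1$ give the bound on $x_e$. If $\hat R_e<1$, then $R_e=1$ forces $v'$ to be open. Hence $R_{v'}=1$ and $x_e=1+\kappa_e$. The other case is the same with $v$. $\square$

The second lemma says that each source imitates her output probe. Its proof is in Section 5.4.

**Lemma 5.** *Consider a regular profile in which all arcs have $x_e=1+O^*(\lambda^4)$, all sources have $|x_e-1|\le\lambda^5$, and all internal chords have $R_e=1$. Then for every $s\in[d]$,*

$$x_{o_s}=1+\lambda^4\implies\hat R_{f_s}<1,\qquad x_{o_s}=1-\lambda^4\implies\hat R_{f_s}>1.$$

### 5.3 Proof of Theorem 2

**From equilibria to solutions.** Let $\mathbf m$ be an equilibrium and $\mathbf p=\mathbf p(\mathbf m)$. By Lemma 4, $\mathbf p\in[-1,1]^d$. By Lemma 3, all gate equations hold. So the result wires and null wires carry their intended numbers exactly, and

$$\hat R_{o_s}=\frac1{1+\mu^3F_s(\mathbf p)}.\tag{14}$$

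Suppose $F_s(\mathbf p)>0$. Lemma 4 gives $x_{o_s}=1+\lambda^4$. Lemma 5 gives $\hat R_{f_s}<1$. Lemma 4 then gives $p_s=1$. The case $F_s(\mathbf p)<0$ is symmetric, so (1) holds.

**From solutions to equilibria.** Let $\mathbf p$ solve (1). Set $x_{f_s}=1+\lambda^5p_s$ and evaluate the gates in order. All wires then carry $1+O^*(\lambda^5)$. Whatever numbers the probes receive, all internal probes have $R_e=1$, and (14) holds. For now, set $x_v=1$ for all valves.

Choose any numbers $x_{o_s}\in[1-\lambda^4,1+\lambda^4]$. The equation $R_f=1$ of an internal wire involves only wires, the probe that produces $f$, and later probes. The producing probe $e$ enters through a single factor, either $x_e$ or $L_c(x_e)$ with $c$ close to $\frac12$.

We can therefore solve these equations for the internal probes in reverse order. Each step increases the largest deviation from 1 by a factor of at most $O(K)$. The resulting numbers are $1+O^*(\lambda^4)$ and depend continuously on the $x_{o_s}$. Lemma 5 applies to every such profile.

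Fix $x_{o_s}=1+\lambda^4\operatorname{sign}F_s(\mathbf p)$ whenever $F_s(\mathbf p)\ne0$. For each remaining $s$, Lemma 5 shows that $\hat R_{f_s}-1$ is positive on the face $x_{o_s}=1-\lambda^4$ and negative on the opposite face. By the Poincaré–Miranda theorem, some choice of the remaining $x_{o_s}$ gives $\hat R_{f_s}=1$ for all these $s$ at once.

By (1), (14) and Lemma 5, every terminal chord now satisfies the conclusions of Lemma 4. If $\hat R_e<1$, open her upper valve until $R_e=1$. If $\hat R_e>1$, open her lower valve instead. By (13), this requires only $x_v=1+O^*(\lambda^4)$ and changes no other ratio. Every valve then has $R_v\ge1$, with equality if she is open.

Thus every bidder is optimal among her ends. By Property 1, all other levels are worse. The profile is an equilibrium, and it maps to $\mathbf p$. $\square$

### 5.4 Proof of Lemma 5

At a level $k$ shared by a probe $e$ and a wire $f$, define a *forward* weight $w_k$ and a *backward* weight $\tilde w_k$ by

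$$(w_k,\tilde w_k)=\begin{cases}(1-\theta_{ef},\ \theta_{fe})&\text{if }k=e^-,\\(\theta_{ef},\ 1-\theta_{fe})&\text{if }k=e^+.\end{cases}$$

Both are $\frac12+O^*(\delta)$. Write $z_f=\log x_f$ for wires and $y_e=\log x_e$ for probes. These numbers are $O^*(\lambda^4)$. Taking logarithms in (7) gives

$$\log\hat R_e=(\Lambda(\mathbf w)\mathbf z)_e+O^*(\lambda^8)\qquad\text{for every probe }e,\tag{15}$$

$$\log\hat R_f=(X\mathbf z)_f-(\Lambda(\tilde{\mathbf w})^T\mathbf y)_f+O^*(\lambda^8)\qquad\text{for every wire }f.\tag{16}$$

For any weights $\mathbf w'$, the internal rows of $\Lambda(\mathbf w')\mathbf h=0$ describe a linear circuit. Let $\mathbf h^s(\mathbf w')$ be the solution that is 1 on source $s$ and 0 on the other sources. By (9),

$$\mathbf h^s(\mathbf w^0)=O^*(1),\qquad\mathbf h^s(\mathbf w')=\mathbf h^s(\mathbf w^0)+O^*(\delta)\quad\text{for }\mathbf w'\in\{\mathbf w,\tilde{\mathbf w}\}.\tag{17}$$

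In this circuit each module acts linearly, and we call its coefficients *gains*. They are fixed rational functions of the weights in the module, smooth near $\mathbf w^0$.

The rows of $\Lambda(\mathbf w)$ are the exact linearizations of the gate equations. So the gains at $\mathbf w$ are the partial derivatives, at the all-ones input, of the function that the module computes. Lemma 2 holds for all $r>1$, and letting $r\to1$ shows the same at $\mathbf w^0$. In particular, PROD and NULL have zero gains at both $\mathbf w$ and $\mathbf w^0$, and gains $O^*(\delta)$ at $\tilde{\mathbf w}$.

**Lemma 6.** *One can fix $B$, and decide whether NULL is followed by INV, so that the following holds in every instance. The entry of $\mathbf h^s(\tilde{\mathbf w})$ on the null wire of $s$ is $-\eta_s\delta+O^*(\delta^2)$, where $\eta_s>0$ and $1/\eta_s=O^*(1)$.*

*Proof.* Let $\gamma$ be the gain of NULL. Since $\gamma(\mathbf w)=\gamma(\mathbf w^0)=0$, Taylor expansion at $\mathbf w^0$ gives

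$$\gamma(\tilde{\mathbf w})=\gamma(\tilde{\mathbf w})+\gamma(\mathbf w)=\sum_k\partial_k\gamma(\mathbf w^0)\,(w_k+\tilde w_k-1)+O^*(\delta^2).\tag{18}$$

By (6), $\theta_{fe}-\theta_{ef}=\delta(a_{e,k}-a_{f,k})/4+O^*(\delta^2)$, in which the anchors have cancelled. Substituting the chord weights gives the following values, up to $O^*(\delta^2)$.

| Type of gate | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $w_k+\tilde w_k-1$ | $-\delta\phi_{e^+}$ | $0$ | $-\delta\phi_{f^+}$ | $\delta(\phi_{f^+}-\phi_{e^+})$ |

All these levels lie within NULL, because its last gate is a product gate. If NULL starts at level $k_0$, then (18) becomes

$$\gamma(\tilde{\mathbf w})=\delta\,\phi_{k_0}P(1/B)+O^*(\delta^2),$$

where the polynomial $P$ depends only on the shape of NULL.

We claim that $P\ne0$. Let $e$ be the probe of the first gate of the INV inside NULL, and let $k=e^-$. This gate has type 1 and gain $w_k$. Since INV is a chain, $\gamma=\gamma_1+w_k\gamma_2$, where $\gamma_1$ and $\gamma_2$ do not depend on $w_k$. The second term is the gain of the inverted branch, which is $-1$ at $\mathbf w^0$. Hence $\partial_k\gamma(\mathbf w^0)=-2$.

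The level $e^+$ is an end of no other arc, so $\phi_{e^+}$ occurs in no other term of (18). The corresponding coefficient of $P$ is therefore 2.

Fix an integer $B\ge5$ with $P(1/B)\ne0$, and append INV exactly when $P(1/B)>0$. At $\tilde{\mathbf w}$, the gates between the source and NULL have gain $1+O^*(\delta)$, and INV has gain $-1+O^*(\delta)$. The lemma follows with $\eta_s=\phi_{k_0}|P(1/B)|$. $\square$

*Proof of Lemma 5.* Fix $s$ and let $\mathbf h=\mathbf h^s(\tilde{\mathbf w})$. Multiply (16) by $h_f$ and sum over all wires. Internal wires have $\hat R_f=1$, and $\mathbf h$ vanishes on the other sources. So

$$\log\hat R_{f_s}=\mathbf h^TX\mathbf z-\mathbf y^T\Lambda(\tilde{\mathbf w})\mathbf h+O^*(\lambda^8).\tag{19}$$

We first bound $\mathbf h^TX\mathbf z$. By (15) and (9), $\mathbf z=\sum_tz_{f_t}\mathbf h^t(\mathbf w)+O^*(\lambda^8)$. Since $z_{f_t}=O(\lambda^5)$, (17) yields

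$$\mathbf h^TX\mathbf z=\sum_tz_{f_t}\,\mathbf h^s(\mathbf w^0)^TX\,\mathbf h^t(\mathbf w^0)+O^*(\lambda^8).$$

The vector $\mathbf h^t(\mathbf w^0)$ vanishes on both wires leaving block $t$. It is therefore supported on wires lying entirely in that block. Such wires from different blocks do not cross, so the terms with $t\ne s$ vanish. The term $t=s$ vanishes by skew-symmetry. Thus $\mathbf h^TX\mathbf z=O^*(\lambda^8)$.

Next, $\Lambda(\tilde{\mathbf w})\mathbf h$ is zero on internal probes. At $o_t$, it is minus the sum of the entries of $\mathbf h$ on the result wire and the null wire of $t$.

Every path from a source to a result wire passes through one PROD module in the input block and at least one more afterwards. So $\mathbf h$ is $O^*(\delta^2)$ on all result wires. It is zero on the null wires with $t\ne s$, and Lemma 6 gives its entry on the null wire of $s$. Substituting in (19),

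$$\log\hat R_{f_s}=-\eta_s\lambda^3\,y_{o_s}+O^*(\lambda^8).$$

If $x_{o_s}=1\pm\lambda^4$, the right side is $\mp\eta_s\lambda^7+O^*(\lambda^8)$, which has the required sign. $\square$
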